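# Betti numbers of subgroup intervals and a proof of Mann's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Mann's conjecture that the probabilistic zeta function of every positively finitely generated profinite group converges absolutely in a half-plane. The theorem holds in a stronger topological form, with each Möbius number replaced by the total Betti number of the corresponding subgroup interval. We also prove Lucchini's conjectured bounds for almost simple groups, and show that the coset poset of a finite $d$-generated group $G$ has total Betti number at most $|G|^{d+c}$, for an absolute constant $c$.

## 1. Introduction

### Background

Let $\mu$ be the Möbius function of the subgroup lattice of a finite group $G$. Hall [Ha] showed that
$$P(G,s)=\sum_{H\le G}\mu(H,G)\,|G:H|^{-s}\tag{1}$$
is, for a positive integer $s$, the probability that $s$ random elements generate $G$. The reduced Euler characteristic of the poset $\mathfrak C(G)$ of proper cosets is $-P(G,-1)$. This observation of Bouc led Brown [Br] to study the topology of $\mathfrak C(G)$.

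Brown found its homotopy type for solvable $G$, and Shareshian and Woodroofe [SW] proved that it is never acyclic. Shellability gives no control over the homology of nonsolvable groups: the subgroup lattice is shellable only for solvable groups [Sh], and the coset poset only for complemented groups [Wo].

For a profinite group, (1) is an infinite series over the open subgroups. The group is *positively finitely generated* (PFG) if, for some $k$, it is generated by $k$ random elements with positive probability. Mann [M1] conjectured that these probabilities are then interpolated by a natural analytic function. He later made this precise [M2].

**Mann's conjecture.** If $G$ is PFG, then $|\mu(H,G)|$ is polynomially bounded in $|G:H|$, and the number of subgroups of index $m$ with $\mu(H,G)\ne0$ is polynomially bounded in $m$. Equivalently, (1) converges absolutely in a half-plane.

The main previous results are these.

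- Mann [M2] treated arithmetic groups with the congruence subgroup property.
- Lucchini [L1] proved the conjecture for prosolvable groups.
- Lucchini [L2, L3] reduced it to conjectural uniform bounds for finite almost simple groups.
- Colombo and Lucchini [CL] proved those bounds for alternating and symmetric groups.

The groups of Lie type remained open. See [Zi] for a family of small rank, and [DD, DG] for partial results on linear groups.

### Results

Fix any field $\mathbf k$. For a finite poset $\mathcal P$, let $\beta(\mathcal P)$ be the total dimension of the reduced homology of its order complex over $\mathbf k$. Thus $\beta(\varnothing)=1$. Let $\beta(H,G)$ be this number for the open interval $(H,G)$, and put $\beta(G,G)=1$. Since $\mu$ is a reduced Euler characteristic, $|\mu(H,G)|\le\beta(H,G)$. Define
$$D_s(G)=\sum_{H}\beta(H,G)\,|G:H|^{-s},$$
summed over the open subgroups. In the following theorems, $c$ is an absolute constant, independent also of $\mathbf k$.

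**Theorem A.** Let $a\ge0$, and let $G$ be a profinite group with at most $m^a$ maximal open subgroups of index $m$, for every $m$. Then $D_{2a+c}(G)\le2$.

By Mann and Shalev [MS], a group is PFG exactly when this hypothesis holds for some $a$.

**Corollary.** Mann's conjecture is true. With $a$ as above, the series (1) converges absolutely for $\operatorname{Re}s\ge 2a+c$. At each integer $k\geq 2a+c$ it equals the probability that $k$ random elements generate $G$.

The last assertion follows from Hall's formula by passing to the limit over finite quotients.

**Theorem B.** Every finite almost simple group $X$ satisfies $D_c(X)\le2$. In particular, $|\mu(H,X)|\le|X:H|^c$, and at most $m^c$ subgroups of index $m$ have $\mu(H,X)\ne0$.

**Theorem C.** If $G$ is a finite $d$-generated group, then
$$\beta(\mathfrak C(G))\le\sum_{H\le G}|G:H|\,\beta(H,G)\le|G|^{d+c}.$$

An exponent linear in $d$ is necessary. For $G=C_p^d$ one has $\beta(\mathfrak C(G))=\prod_{i=1}^d(p^i-1)\ge|G|^{(d-1)/2}$.

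### Method

We construct small auxiliary posets whose fixed subposets are acyclic for most subgroups, and combine them by joins. For a group $S$ of Lie type, the only proper subgroups that survive are completely reducible and have index at least $|S|^\varepsilon$. There are only $|S|^{O(1)}$ of these. Passing from a group to its chief factors costs only an additive constant in the exponent. The gain of $|S|^\varepsilon$ therefore closes an induction on $|S|$, uniformly in the rank and the field.

### Notation and quoted results

From now on groups are finite unless stated otherwise, and implied constants are absolute. We use the following invariants.

- $d(G)$ is the least number of generators of $G$.
- $\operatorname{ab}(G)$ is the product of the orders of the abelian composition factors.
- $\nu(G)$ is the number of nonabelian composition factors.
- $\rho(G)$ is the largest $r$ such that $T^r$ is a section of $G$ for some nonabelian simple $T$. For solvable $G$ we put $\rho(G)=1$.

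We use the classification of finite simple groups and the following results. Further standard facts on groups of Lie type are stated in Section 6.

**(Q1)** A nonabelian simple group $S$ is 2-generated, so $|\operatorname{Aut}S|\le|S|^2$. The group $\operatorname{Out}S$ has a subnormal series with at most five factors, all cyclic (see [GLS]).

**(Q2)** A finite completely reducible linear group of dimension $n$, over any field, is generated by at most $3n/2$ elements [KR].

**(Q3)** A primitive permutation group $G$ of degree $m$ has $\operatorname{ab}(G)\le m^4$ and $\nu(G)\le\log_2m$. This is [Py, Theorem 2.10]; see [GMP] for a proof.

**(Q4)** Jaikin-Zapirain and Pyber [JP] bound the number of conjugacy classes of $d$-generated subgroups, for $d\ge1$, by:

- $m^{O(d)}$, for primitive subgroups of $\operatorname{Sym}(m)$;
- $|V|^{O(d)}$, for irreducible subgroups of $\operatorname{GL}(V)$, where $V$ is an $\mathbb F_p$-space;
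- $2^{O(dm)}$, for transitive subgroups of $\operatorname{Sym}(m)$.

**(Q5)** A subgroup of $\operatorname{Sym}(n)$ that is transitive on 2-subsets and does not contain $\operatorname{Alt}(n)$ has order $n^{O(\log n)}$. This follows from [Ca, Theorem 6.1], since the other large primitive groups listed there preserve a nontrivial graph.

## 2. Two ways to bound Betti numbers

Let $\mathcal U$ be an *upper set* of subgroups of $G$, that is, a nonempty set closed under taking overgroups. A *module* $M$ consists of finite-dimensional $\mathbf k$-spaces $M(K)$ for $K\in\mathcal U$, with compatible maps $M(K)\to M(H)$ for $H\le K$. These are the modules over an incidence algebra, which has finite global dimension.

The simple module $E_H$ is $\mathbf k$ at $H$ and zero elsewhere. Its projective cover $P_H$ is $\mathbf k$ at each $K\le H$ and zero elsewhere, with identity maps between the nonzero spaces. We have $\operatorname{Hom}(P_H,M)=M(H)$. The pointwise tensor product satisfies
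$$P_A\otimes P_B=P_{A\cap B},$$
where the right side is zero if $A\cap B\notin\mathcal U$.

For a bounded complex $C$ of modules, let $b_H(C)$ be the total multiplicity of $P_H$ in its minimal projective resolution. Equivalently,
$$b_H(C)=\dim H^*\operatorname{Hom}(R,E_H)$$
for any bounded complex $R$ of projectives quasi-isomorphic to $C$. We need three standard facts.

**(B1)** $b_H(C)$ is at most the total multiplicity of $P_H$ in any such $R$.

**(B2)** In a short exact sequence of complexes, each of the three values of $b_H$ is at most the sum of the other two.

**(B3)** $b_H(E_K)=\beta(H,K)$ if $H\le K$, and $b_H(E_K)=0$ otherwise.

The first is immediate, and the second follows from the long exact sequence. For the third (compare [Ci]), form the complex with a summand $P_{H_i}$ in degree $i$ for each chain $H_i<\dots<H_0=K$ in $\mathcal U$. Its value at $J\le K$ is the augmented chain complex of $[J,K)$, so it resolves $E_K$. For $H<K$, applying $\operatorname{Hom}(-,E_H)$ gives a shift of the augmented cochain complex of $(H,K)$.

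**Lemma 2.1.** Let $\mathcal V\subseteq\mathcal U$ be upper sets. Let $I$ be the quotient of $P_G$ that is $\mathbf k$ on $\mathcal V$ and zero elsewhere. For $H\in\mathcal U$,
$$\beta(H,G)\le\sum_{\substack{A\in\mathcal U,\ B\in\mathcal V\\A\cap B=H}}b_A(I)\,\beta(B,G).$$

*Proof.* Let $R$ be the minimal resolution of $E_G$. A nonzero map $P_B\to P_{B'}$ forces $B\le B'$. So the summands $P_B$ with $B\in\mathcal V$ form a subcomplex $R'$, and $R'$ agrees with $R$ at every member of $\mathcal V$. Hence $I\otimes R'$ is quasi-isomorphic to $E_G$. Replace $I$ by its minimal resolution and apply (B1) and (B3). ∎

A *labelled poset* for $G$ is a finite poset $\mathcal P$ with a proper subgroup $G_x<G$ attached to each element $x$. For a chain $\sigma$, put $G_\sigma=\bigcap_{x\in\sigma}G_x$. We include the empty chain, with $G_\varnothing=G$. For $s\ge0$, set
$$\mathcal P^K=\{x:K\le G_x\},\qquad\|\mathcal P\|_s=\sum_\sigma|G:G_\sigma|^{-s}.$$
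We say that $\mathcal P$ *kills* $K$ if $\beta(\mathcal P^K)=0$. This holds, for instance, if $\mathcal P^K$ has a greatest or a least element.

The join (ordinal sum) of labelled posets kills every subgroup killed by one of its factors. The index of an intersection is at least the geometric mean of the indices, so
$$\|\mathcal P_1*\dots*\mathcal P_r\|_{rs}\le\prod_i\|\mathcal P_i\|_s.\tag{2}$$

**Lemma 2.2.** For every labelled poset $\mathcal P$ and every $H\le G$,
$$\beta(H,G)\le\#\{\sigma:G_\sigma=H\}+\sum_{H\le K<G}\beta(\mathcal P^K)\,\beta(H,K).$$

*Proof.* Let $\mathcal U$ consist of all subgroups. The augmented chain complexes of the posets $\mathcal P^K$ form a complex $C$ of projectives, with one summand $P_{G_\sigma}$ for each chain $\sigma$.

Let $C'$ be the subcomplex obtained by replacing $C(G)$ by zero. Since $\mathcal P^G$ is empty, $C/C'$ is a shift of $E_G$. Listing the proper subgroups by nondecreasing order gives a filtration of $C'$ whose factors are the complexes $C(K)$, each supported at a single subgroup $K$. Such a factor is quasi-isomorphic to a sum of $\beta(\mathcal P^K)$ shifts of $E_K$. Now apply (B1)–(B3). ∎

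## 3. Chief factors

This section is a homological version of the factorization of $P(G,s)$ due to Gaschütz and Brown [Br], and of Lucchini's reduction [L2, L3].

For $N\trianglelefteq G$, a *supplement* to $N$ is a subgroup $H$ with $HN=G$. Let $D_s(G,N)$ be the part of the sum $D_s(G)$ coming from supplements to $N$.

**Lemma 3.1.** $D_s(G)\le D_s(G/N)\,D_s(G,N)$.

*Proof.* Apply Lemma 2.1 with $\mathcal U$ all subgroups and $\mathcal V$ the supplements. Then $I$ is the pullback of $E_{G/N}$ along $K\mapsto KN/N$. Pullback is exact and sends $P_{A/N}$ to $P_A$. So $b_A(I)\le\beta(A/N,G/N)$ if $A\ge N$, and $b_A(I)=0$ otherwise. Finally, if $A\ge N$ and $BN=G$, then $|G:A\cap B|=|G:A||G:B|$. ∎

If $N$ is an abelian minimal normal subgroup, its proper supplements are complements and are maximal. There are at most $|N|^{d(G)}$ complements, so
$$D_s(G,N)\le1+|N|^{d(G)-s}.\tag{3}$$

**Lemma 3.2.** Suppose $L$ has a unique minimal normal subgroup $N$, and $N$ is nonabelian. Then any group $J$ has at most $\rho(J)$ normal subgroups with quotient isomorphic to $L$.

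*Proof.* Let $J_1,\dots,J_r$ be distinct such subgroups. For $j\ne i$, the image of $J_j$ in $J/J_i$ is nontrivial and normal, so it contains $N$. Taking iterated commutators shows that the same holds for $\bigcap_{j\ne i}J_j$. Hence the image of $J$ in $L^r$ contains $N^r$. ∎

**Proposition 3.3.** Let $N=S_1\times\dots\times S_t$ be a nonabelian minimal normal subgroup of $G$, with simple factors $S_i$. Put $S=S_1$ and $X=N_G(S)/C_G(S)$. There is a number
$$\kappa\le\min\{|N|^{d(G)},\ |N|^3\rho(G)\}$$
such that
$$D_0(G,N)\le|N|^4(1+\kappa)\,D_0(X,S),\tag{4}$$
and, for $s\ge1$,
$$D_s(G,N)\le D_{s-1}(X,S)+|N|^4D_0(X,S)\bigl(|N|^{-s/2}+\kappa|N|^{-s}\bigr).\tag{5}$$

*Proof.* Let $\mathcal U$ be the set of supplements to $N$. Each $H\in\mathcal U$ permutes the $S_i$ transitively. The image $Y(H)$ of $N_H(S)$ in $X$ is a supplement to $S$. We apply Lemma 2.1 with $\mathcal V=\{H\in\mathcal U:Y(H)=X\}$.

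*Step 1: aligning two supplements.* Let $A,A'\in\mathcal U$. Choose $a_i\in A$ with $S^{a_i}=S_i$, and $n_i\in N$ with $a_in_i\in A'$, taking $a_1=n_1=1$. Let $x\in N$ have the same $i$th coordinate as $n_i$, for each $i$.

Then $x$ centralizes $S$. The elements $a_i^x\in A^x$ and $a_in_i\in A'$ induce the same isomorphism $\alpha_i:S\to S_i$. For $g\in G$ with $S_i^g=S_j$, write
$$g_{(i)}=\alpha_i\,g\,\alpha_j^{-1}\in X,$$
composing from left to right.

*Step 2: the module $I$.* Let $Y$ be a supplement to $S$ in $X$, and put $U=Y\cap S$. Say that $A\in\mathcal U$ has *type $Y$* if $Y(A)=Y$ and $U\le A$. The projection of $A\cap N$ to $S$ then lies in $U$. So $A\cap N$ is a product of $t$ conjugates of $U$, and $|G:A|=|X:Y|^t$.

Suppose $A$ and $A'$ have type $Y$. Both $A^x$ and $A'$ lie in the subgroup
$$\{g\in G:g_{(i)}\in Y\text{ for all }i\}.$$
This subgroup meets $N$ in a group of order $|U|^t$, so both equal it. Thus all subgroups of type $Y$ are conjugate, and there are at most $|X:Y|^t$ of them.

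Suppose $H\in\mathcal U$ and $Y(H)\le Y$. Then $N_H(S)$ normalizes $U$. The subgroup $H\langle U^h:h\in H\rangle$ has type $Y$, because $Y(H)U=Y$. By comparing orders, it is the only subgroup of type $Y$ containing $H$.

It follows that the pullback of $P_Y$ along $H\mapsto Y(H)$ is the direct sum of the $P_A$ with $A$ of type $Y$. The pullback of $E_X$ is $I$. Pulling back the minimal resolution of $E_X$ over the supplements to $S$ gives
$$\sum_Ab_A(I)\,|G:A|^{-s}\le\sum_{YS=X}\beta(Y,X)\,|X:Y|^{t(1-s)}.\tag{6}$$
The right side is at most $|N|D_0(X,S)$ for $s=0$, and at most $D_{s-1}(X,S)$ for $s\ge1$.

*Step 3: diagonal members of $\mathcal V$.* For $B\in\mathcal V$, the projection of $B\cap N$ to $S$ is normal in $X$. So either $B\cap N=1$, or $B\cap N$ is subdirect in $N$. Let $\mathcal D$ be the set of members of the second kind.

For $B\in\mathcal D$, Scott's lemma says that $B\cap N$ is a product of full diagonal subgroups over the blocks of a partition of $\{1,\dots,t\}$. This partition is $G$-invariant. Such a product is self-normalizing in $N$, so $B=N_G(B\cap N)$. If $B\ne G$, the blocks have size at least 2, and $|G:B|\ge|N|^{1/2}$.

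A chain $B_1<\dots<B_r=G$ in $\mathcal D$ is determined by $B_1\cap N$ and the blocks $\Delta_1\supsetneq\dots\supsetneq\Delta_r=\{1\}$ containing 1. The block sizes at least halve at each step. Recording each block as a subset of its predecessor takes at most $3t$ bits in all. Given the blocks, there are at most $|\operatorname{Aut}S|^t$ choices for $B_1\cap N$. So there are at most $8^t|S|^{2t}\le|N|^3$ such chains.

A total Betti number is at most the number of chains. Therefore
$$\sum_{B\in\mathcal D}\beta(B,G)\le|N|^3,\qquad\beta(B,G)\le|N|^3\quad\text{for }B\in\mathcal V\setminus\mathcal D.\tag{7}$$

*Step 4: complements.* Let $\kappa=|\mathcal V\setminus\mathcal D|$. These subgroups are complements to $N$, so $\kappa\le|N|^{d(G)}$. Each such complement $A$ gives an epimorphism
$$\varphi:N_G(S)/N\cong N_A(S)\to X.$$
By Lemma 3.2, there are at most $|\operatorname{Aut}X|\,\rho(G)\le|S|^2\rho(G)$ possible maps $\varphi$.

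Suppose $A$ and $A'$ give the same $\varphi$, and align them as in Step 1. For $g$ in $A^x$ or in $A'$, we have $g_{(i)}=\varphi(a_iga_j^{-1}N)$. Elements of $A^x$ and $A'$ in the same coset of $N$ therefore act identically on $N$. They are equal, since $Z(N)=1$. Thus $A^x=A'$, and $\kappa\le|N|^3\rho(G)$.

*Conclusion.* Lemma 2.1, (6) and (7) give (4). For (5), use $|G:A\cap B|=|G:A|$ when $B=G$, and $|G:A\cap B|\ge|G:B|$ otherwise. ∎

## 4. Counting completely reducible groups

In this section $V$ is a nonzero $\mathbb F_p$-space of cardinality $v$. Let $Z\le\operatorname{GL}(V)$ be an abelian $p'$-group such that $V$ is a sum of at most $n$ irreducible $Z$-modules. Put $\Gamma=N_{\operatorname{GL}(V)}(Z)$. The basic example is $V=\mathbb F_q^n$, with $Z$ the scalars and $\Gamma=\Gamma\mathrm L_n(q)$.

**Lemma 4.1.** We have $|\Gamma|\le v^{3n}$ and $\rho(\Gamma)\le4n$. Every completely reducible subgroup $K\le\Gamma$ satisfies
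$$d(K)\le4n,\qquad\operatorname{ab}(K)\le v^3,\qquad\nu(K)\le\log_2v.$$

*Proof.* The subalgebra of $\operatorname{End}V$ spanned by $Z$ is a product of $r\le n$ fields $\mathbb F_{q_i}$. The centralizer of $Z$ is $C=\prod\operatorname{GL}_{n_i}(q_i)$, with $\sum n_i\le n$, and $|C|\le v^n$.

The quotient $\Gamma/C$ embeds in the automorphism group of this algebra. That group is a product of $r$ cyclic groups, of total order at most $v$, extended by a subgroup of $\operatorname{Sym}(r)$. Hence $|\Gamma|\le v^{n+1}r!\le v^{3n}$, and every subgroup of $\Gamma/C$ is $2n$-generated.

By Clifford's theorem, $K\cap C$ is completely reducible over $\mathbb F_p$. It is then completely reducible on each component $\mathbb F_{q_i}^{n_i}$ over $\mathbb F_{q_i}$, because the Jacobson radical of a group algebra commutes with extensions of finite fields. Over a common extension field it therefore has a faithful completely reducible representation of dimension at most $n$. By (Q2), $d(K)\le3n/2+2n\le4n$.

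Suppose $T^e$ is a section of $\Gamma$, with $T$ nonabelian simple. Choose a prime $\ell\ne p$ dividing $|T|$. Some $\ell$-subgroup of $\Gamma$ maps onto $C_\ell^e$. It is completely reducible by Maschke's theorem, so $e\le4n$.

If $K$ is irreducible, the last two bounds follow from (Q3) applied to $V\rtimes K$. In general $K$ is a subdirect product of irreducible groups. Its composition factors occur among theirs, counted with multiplicity, which gives the same bounds. ∎

**Proposition 4.2.** There are at most $v^{O(n)}$ completely reducible groups $K$ with $Z\le K\le\Gamma$.

*Proof.* We first count these groups up to conjugacy in $\operatorname{GL}(V)$.

Write $V=V_1\oplus\dots\oplus V_r$ with each $V_j$ irreducible for $K$. Let $K_j$ be the group induced on $V_j$, and put $v_j=|V_j|$. Lemma 4.1 applies to $K_j$, with $v_j$ in place of $v$. There are at most $v$ possible sequences of dimensions. By (Q4), there are $v_j^{O(n)}$ possible conjugacy classes for $K_j$. Fix the $V_j$ and representatives $K_j$.

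We build $K$ one summand at a time. Suppose its image $J$ on $V_1\oplus\dots\oplus V_{j-1}$ is known. Then $d(J)\le 4n$ and $\rho(J)\le4n$. By Goursat's lemma, the image on the first $j$ summands is determined by a subgroup $M\trianglelefteq K_j$ and an epimorphism $J\to K_j/M$. We show that there are $v_j^{O(n)}$ choices for each.

*Normal subgroups.* Fix a chief series of $K_j$. Suppose normal subgroups $M$ and $M'$ cover the same nonabelian factors of this series. Taking commutators shows that $M\cap M'$ covers them too. So $M$ and $M'$ have the same solvable residual.

There are thus at most $2^{\nu(K_j)}\le v_j$ choices for the solvable residual $R$ of $M$. The group $M$ is completely reducible, so it is $4n$-generated. Also $M/R$ lies in the solvable radical of $K_j/R$, which has order at most $v_j^3$. This leaves at most $v_j^{12n+1}$ choices for $M$.

*Epimorphisms.* We lift an epimorphism along a chief series of $K_j/M$. Let $N$ be a minimal normal subgroup of a group $Q$, and fix an epimorphism $J\to Q/N$. If $N$ is abelian, there are at most $|N|^{4n}$ lifts to $Q$.

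If $N=T^t$ is nonabelian, a surjective lift is determined by its composite with $Q\to L=Q/C_Q(N)$. By Lemma 3.2, this composite has at most $4n$ possible kernels. Two composites with the same kernel differ by an automorphism of $L$ that is trivial on $L/N$. Such an automorphism is determined by its action on $N$. The permutation it induces on the $t$ factors centralizes a transitive group, so there are at most $t$ choices for it. The number of these automorphisms is thus at most $t|\operatorname{Aut}T|^t\le|N|^3$.

Altogether, the number of epimorphisms $J\to K_j/M$ is at most
$$\operatorname{ab}(K_j)^{4n}\,|K_j|^3\,(4n)^{\nu(K_j)}\le v_j^{O(n)}.$$

Since $\prod v_j=v$, the groups $K$ lie in $v^{O(n)}$ conjugacy classes of $\operatorname{GL}(V)$.

Finally, suppose $K$ and $K^g$ both lie between $Z$ and $\Gamma$. Then $gZg^{-1}$ is an $n$-generated subgroup of the Fitting subgroup of $K$, which has order at most $v^3$. So there are at most $v^{3n}$ choices for $gZg^{-1}$, and each determines the coset $g\Gamma$. Each conjugacy class therefore contributes at most $v^{3n}|\Gamma|\le v^{6n}$ groups. ∎

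## 5. Alternating groups

The next proposition is the homological form of the theorem of Colombo and Lucchini [CL]. Like them, we use a closure operator on transitive groups.

**Proposition 5.1.** There is an absolute constant $s$ such that $D_s(X,\operatorname{Alt}(n))\le8$ for all large $n$ and $X\in\{\operatorname{Alt}(n),\operatorname{Sym}(n)\}$.

*Proof.* We construct three labelled posets that together kill all proper supplements, each with norm at most 2 at some absolute exponent. Lemma 2.2 and (2) then give the result.

*Intransitive groups.* Let $\mathcal P_1$ consist of the nonempty subsets of $\{2,\dots,n\}$, labelled by their stabilizers. If $K$ is intransitive, the complement of the orbit of 1 is the greatest element of $\mathcal P_1^K$.

A nonempty chain determines an ordered partition of $\{1,\dots,n\}$ into $k\ge2$ parts. For given part sizes, the number $M$ of ordered partitions is at least $M_k=n!/(n-k+1)!$. Each has stabilizer of index at least $M/2\ge M^{1/2}$ in $X$. There are $\binom{n-1}{k-1}\le M_k$ sequences of sizes. Hence
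$$\|\mathcal P_1\|_6\le1+\sum_{k=2}^nM_k^{-1}\le2.$$

*Transitive groups with several orbits on 2-subsets.* For $K\le\operatorname{Sym}(n)$, let $\overline K$ be the group of all permutations preserving each $K$-orbit on 2-subsets. Call $K$ *closed* if $K=\overline K$.

Let $\mathcal P_2$ be the poset of closed transitive groups $H<\operatorname{Sym}(n)$, with $H$ labelled by $H\cap X$. If $K$ is transitive on points but not on 2-subsets, then $\overline K$ is the least element of $\mathcal P_2^K$.

Let $H\in\mathcal P_2$. Declare $i\sim j$ if $i=j$ or $(i\,j)\in H$. This is an equivalence relation with $k\ge2$ classes of equal size $m$. We have $H=\operatorname{Sym}(m)\wr H_1$ for a transitive group $H_1\le\operatorname{Sym}(k)$. We claim that
$$|\operatorname{Sym}(n):H|\ge k^{n/4}.\tag{8}$$

If $m\ge2$, the index is at least the number of partitions into $k$ blocks of size $m$. That number is at least $(k!)^{m-1}\ge k^{n/4}$.

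If $m=1$, then $H$ contains no 3-cycle, since a closed group containing $(i\,j\,l)$ contains $(i\,j)$. We use Bochert's argument. Let $\Sigma$ be a base for $H$ of least size, and suppose $|\Sigma|>n/2$. Its complement is not a base, so some $g\in H\setminus\{1\}$ is supported in $\Sigma$. Choose a point $i$ moved by $g$, and $h\in H\setminus\{1\}$ fixing $\Sigma\setminus\{i\}$ pointwise. The supports of $g$ and $h$ meet exactly in $i$, so $[g,h]$ is a 3-cycle, a contradiction. Hence $|\Sigma|\le n/2$, and the index is at least $\lceil n/2\rceil!\ge n^{n/4}$ for large $n$. This proves (8).

Next, $H_1$ has a transitive subgroup $T$ with $d(T)\le\log_2k$. To see this, consider any intransitive subgroup of $H_1$. A random element of $H_1$ stabilizes a given orbit $O$ of this subgroup with probability at most $|O|/k$. So it stabilizes at most one orbit on average. The identity stabilizes at least two, so some element stabilizes none. Adjoining that element at least halves the number of orbits, and we repeat.

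Thus $H$ contains $H_0=\operatorname{Sym}(m)\wr T$. By (Q4), the number of possibilities for $H_0$ is at most
$$k^n\,k!\,2^{O(k\log k)}\le k^{O(n)}.$$
The group $H_0$ has at most $k$ orbits on 2-subsets. A chain of closed overgroups of $H_0$ is determined by a chain of partitions of this set of orbits. There are at most $2^kk^{2k}$ such chains. With (8), this gives
$$\|\mathcal P_2\|_s\le1+\sum_{k\ge2}k^{O(n)-sn/5}\le2$$
for a large absolute $s$.

*Groups transitive on 2-subsets.* Let $\mathcal P_3$ consist of the subgroups of $X$ that are transitive on 2-subsets and do not contain $\operatorname{Alt}(n)$, each labelled by itself. It kills each of its members.

These groups are primitive. By (Q5) they have order $2^{O(\log^2n)}$, so they are generated by $O(\log^2n)$ elements. By (Q4) there are at most $n!\,2^{O(\log^3n)}$ of them. Each has $2^{O(\log^4n)}$ chains of subgroups, because a maximal chain is obtained by adjoining $O(\log^2n)$ elements in turn.

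For large $n$, therefore, $\mathcal P_3$ has at most $(n!)^2$ chains, and every label has index at least $(n!)^{1/2}$. So $\|\mathcal P_3\|_6\le2$. ∎

## 6. Groups of Lie type

Let $X$ be almost simple with socle $S$ of Lie type in characteristic $p$. We assume that $|S|$ exceeds a suitable absolute constant.

### Subgroups of small index

For classical $S$, let $V=\mathbb F_q^n$ be the natural module. In the unitary case $q$ is a square. In the odd-dimensional orthogonal case we take $q$ odd. We use two standard facts.

**(Q6)** There is an absolute $n_0$ with the following property. Suppose $S$ is classical with $n\ge n_0$, and $M$ is a maximal subgroup of $X$ with $MS=X$ and $|X:M|<|S|^{1/3}$. Then one of the following holds:

- $M\cap\mathrm{P\Gamma L}(V)$ stabilizes a nonzero proper subspace of $V$;
- $q$ is even, $S=\operatorname{Sp}_n(q)$ and $M\cap S=\mathrm O_n^\pm(q)$.

This follows from Aschbacher's theorem, the orders of the geometric subgroups [KL, Chapter 4], and Liebeck's bound for the remaining subgroups [Li]. All other maximal supplements have order at most $|S|^{1/2+o(1)}$ as $n\to\infty$, uniformly in $q$.

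**(Q7)** If the rank of $S$ is bounded, every proper subgroup of $S$ has index at least $|S|^\varepsilon$, where $\varepsilon>0$ depends only on the bound [KL, §§5.2–5.3].

We take $n_0\ge60$.

**Lemma 6.1.** Let $S$ be classical with $n\ge n_0$. A subspace $U$ of $V$ or $V^*$ of dimension $k$, where $1\le k\le n/2$, has at least $q^{kn/25}$ images under $S$.

*Proof.* By duality we may take $U\le V$. Let $\mathcal I$ be the full isometry group, or $\operatorname{GL}(V)$ in the linear case. Put $j=\lceil k/5\rceil$ and choose independent vectors $u_1,\dots,u_j\in U$.

We claim that $u_i$ has at least $q^{n-2j-2}$ images under the pointwise stabilizer of $u_1,\dots,u_{i-1}$ in $\mathcal I$. This is clear in the linear case. Otherwise, choose a nondegenerate subspace $W$ of dimension at most $2j$ containing all the $u_i$, and a hyperbolic pair $e,f\in W^\perp$. For every $y\in W^\perp\cap\langle e,f\rangle^\perp$, some vector $w=e+\lambda f+y$ is singular. By Witt's lemma, each resulting $u_i+w$ is such an image. This proves the claim.

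The tuple $(u_1,\dots,u_j)$ thus has at least $q^{j(n-2j-2)}$ images under $\mathcal I$. Each image of $U$ contains at most $q^{jn/2}$ of them. The quasisimple classical group has index at most $q^2$ in $\mathcal I$. So the number of $S$-images of $U$ is at least
$$q^{j(n/2-2j-4)}\ge q^{jn/5}\ge q^{kn/25},$$
using $j\le n/10+1$ and $n\ge60$. ∎

**Proposition 6.2.** There is an absolute $\varepsilon\in(0,1)$ such that $X$ has a labelled poset $\mathcal P$ with $\|\mathcal P\|_{250}\le4$ that kills every proper supplement to $S$ of index less than $|S|^\varepsilon$.

*Proof.* In bounded rank, (Q7) lets us take $\mathcal P$ empty. So assume $S$ is classical with $n\ge n_0$, and take $\varepsilon\le1/100$.

The group $X$ acts on pairs $(U,W)$ of subspaces $U\le V$ and $W\le V^*$, preserving componentwise inclusion. The subgroup $X^0=X\cap\mathrm{P\Gamma L}(V)$ has index at most 2. Elements outside it occur only in the linear case, and interchange the two sides.

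Let $\mathcal P_1$ consist of the pairs $(U,W)\ne(0,0)$ with both dimensions at most $n/4$, labelled by their stabilizers. Consider a chain whose top element has $\max(\dim U,\dim W)=k$. It is a subchain of a flag built by adjoining at most $2k$ vectors of $V$ or $V^*$. There are at most $(2q^n)^{2k}2^{2k}\le q^{4kn}$ such chains. By Lemma 6.1,
$$\|\mathcal P_1\|_{125}\le1+\sum_{k\ge1}q^{4kn-5kn}\le2.$$

If $S=\operatorname{Sp}_n(q)$ with $q$ even, then $X\le S\rtimes\operatorname{Aut}\mathbb F_q$ acts on the $q^n$ quadratic forms that polarize to the symplectic form. Let $\mathcal P_2$ be the antichain of these forms, labelled by their stabilizers. The $S$-orbits have sizes $q^{n/2}(q^{n/2}\pm1)/2$, so $\|\mathcal P_2\|_{125}\le2$. For other $S$, let $\mathcal P_2$ be empty.

Put $\mathcal P=\mathcal P_1*\mathcal P_2$. The norm bound follows from (2).

Let $K$ be a proper supplement with $|X:K|<|S|^\varepsilon$. Then $|S:K\cap S|<q^{n^2/100}$. By Lemma 6.1, $K\cap S$ stabilizes no subspace of $V$ or $V^*$ with dimension in $[n/4,n/2]$. So $\mathcal P_1^K$ is closed under sums. If it is nonempty, it has a greatest element, and $K$ is killed.

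Suppose $K\cap X^0$ is reducible. It stabilizes a nonzero subspace of $V$ or $V^*$ of dimension at most $n/2$, hence less than $n/4$. This gives a pair $(U,0)$ or $(0,W)$ in $\mathcal P_1$. The sum of its one or two $K$-images lies in $\mathcal P_1^K$, so $K$ is killed.

Suppose instead that $K\cap X^0$ is irreducible. By (Q6), $S$ is symplectic, $q$ is even, and $K$ normalizes $\mathrm O(Q)$ for some $Q\in\mathcal P_2$. Two distinct forms in $\mathcal P_2$ differ by the square of a nonzero linear form, so a group fixing both stabilizes a hyperplane. Thus $Q$ is the only form fixed by $\mathrm O(Q)$, and $K$ fixes $Q$. For the same reason $K$ fixes no other form. So $\mathcal P_2^K$ is a point, and $K$ is killed. ∎

### A linear model

**Lemma 6.3.** There are $V,Z,n$ as in Section 4, with $v^n\le|S|^{O(1)}$, and an irreducible group $\widetilde X$ with $Z\le\widetilde X\le\Gamma$ and $\widetilde X/Z\cong X$.

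*Proof.* Let $\widehat S$ be the simply connected version of $S$. The group $\operatorname{Aut}S$ acts on it [GLS, §2.5]. Choose a nontrivial absolutely irreducible $\widehat S$-module $\mathbb F_q^m$ in characteristic $p$, written over its field of definition. Take the natural module in the classical case, and a module with $m\le248$ in the exceptional case. Then $q^{m^2}\le|S|^{O(1)}$, and $\mathbb F_p\widehat S$ maps onto the matrix ring $\mathrm M_m(\mathbb F_q)$.

Inner and diagonal automorphisms preserve the isomorphism class of this module, and field automorphisms send it to Galois conjugates [KL, §5.4]. They therefore preserve the kernel of $\mathbb F_p\widehat S\to\mathrm M_m(\mathbb F_q)$. Together they generate a subgroup of index at most 6 in $\operatorname{Aut}S$.

So a subgroup $X_1\ge S$ of index $b\le6$ in $X$ acts on $\mathrm M_m(\mathbb F_q)$. The action is faithful because $S$ acts nontrivially. By the Skolem–Noether theorem, $X_1\le\mathrm{P\Gamma L}_m(q)$. If $q=2$, extend scalars to $\mathbb F_4$, so that $q>2$ in all cases.

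The standard embedding $X\le X_1\wr\operatorname{Sym}(b)$ puts $X$ in $\mathrm{P\Gamma L}_m(q)\wr\operatorname{Sym}(b)$. Let $\widetilde X$ be its preimage in $\Gamma\mathrm L_m(q)\wr\operatorname{Sym}(b)$, and set
$$V=(\mathbb F_q^m)^b,\qquad Z=(\mathbb F_q^\times)^b,\qquad n=mb.$$
Since $q>2$, the $Z$-submodules of $V$ are direct sums of $\mathbb F_q$-subspaces of the $b$ summands. The group $\widetilde X$ permutes the summands transitively, and the stabilizer of the first acts irreducibly on it. So $\widetilde X$ is irreducible. Finally, $v^n=q^{m^2b^2}\le|S|^{O(1)}$. ∎

## 7. The induction and the main theorems

**Theorem 7.1.** There are absolute positive constants $\gamma$ and $s_1$ such that every almost simple group $X$ with socle $S$ satisfies
$$D_0(X,S)\le|S|^\gamma\qquad\text{and}\qquad D_{s_1}(X,S)\le2.$$

*Proof.* We prove the first bound by induction on $|S|$. The implied constants below do not depend on $\gamma$.

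Any finite list of socles is covered by taking $\gamma$ large. So are the alternating groups, by Proposition 5.1 and the inequality $D_0(X,S)\le|S|^sD_s(X,S)$. We may therefore assume that $S$ is as in Section 6.

Take $V,Z,n,\widetilde X$ from Lemma 6.3. For $K\le X$, write $\widetilde K$ for its preimage in $\widetilde X$. Let $\mathcal B$ be the poset of nonzero proper $Z$-submodules of $V$, labelled by their stabilizers in $X$. The labels are proper because $\widetilde X$ is irreducible. A maximal chain is determined by at most $n$ vectors, so $\|\mathcal B\|_0\le(2v)^n$.

If $\widetilde K$ is not completely reducible, the socle $V_0$ of the $\widetilde K$-module $V$ belongs to $\mathcal B^K$. It meets every nonzero submodule nontrivially. The order homotopy
$$W\ge W\cap V_0\le V_0$$
contracts $\mathcal B^K$, so $\mathcal B$ kills $K$.

Let $\mathcal Q=\mathcal P*\mathcal B$, with $\mathcal P$ from Proposition 6.2. Then
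$$\|\mathcal Q\|_0\le4|X|^{250}(2v)^n\le|S|^{O(1)}.$$
Let $\mathcal R$ be the set of proper supplements to $S$ that $\mathcal Q$ does not kill. For $K\in\mathcal R$, the group $\widetilde K$ is completely reducible and $|K\cap S|\le|S|^{1-\varepsilon}$. By Proposition 4.2, $|\mathcal R|\le|S|^{O(1)}$.

Sum Lemma 2.2 over all supplements $H$. Overgroups of supplements are supplements, and $\beta(\mathcal Q^K)\le\|\mathcal Q\|_0$. Hence
$$D_0(X,S)\le\|\mathcal Q\|_0\Bigl(1+\sum_{K\in\mathcal R}D_0(K)\Bigr).\tag{9}$$

Fix $K\in\mathcal R$ and apply Lemma 3.1 along a chief series of $K$. By Lemma 4.1, $d(K)\le 4n$ and $\rho(K)\le4n$.

- An abelian chief factor $N$ contributes at most $|N|^{4n+1}$, by (3).
- A nonabelian chief factor $N$ contributes at most $4n|N|^{\gamma+8}$, by (4) and induction.

The induction applies because $K/(K\cap S)$ is solvable, so the product of the orders of the nonabelian chief factors is at most $|K\cap S|<|S|$. Using Lemma 4.1 again,
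$$D_0(K)\le v^{3(4n+1)}(4n)^{\log_2v}\,|K\cap S|^{\gamma+8}\le|S|^{O(1)+(1-\varepsilon)(\gamma+8)}.$$

By (9), there is an absolute $c_1$, independent of $\gamma$, such that
$$D_0(X,S)\le|S|^{c_1+(1-\varepsilon)\gamma}.$$
Choosing $\gamma\ge c_1/\varepsilon$ completes the induction.

For the second bound, first let $S$ be as in Section 6. Suppose $H$ is a supplement of index less than $|S|^\varepsilon$. Then $\mathcal P$ kills every $K$ with $H\le K<X$. So Lemma 2.2 gives $\beta(H,X)\le\#\{\sigma:X_\sigma=H\}$, where $\sigma$ runs over the chains of $\mathcal P$. The first bound handles the supplements of larger index. For $s\ge\max(250,\gamma/\varepsilon)$ we get
$$D_s(X,S)\le\|\mathcal P\|_s+|S|^{\gamma-\varepsilon s}\le5.$$

Together with Proposition 5.1, this bounds $D_s(X,S)$ by an absolute constant for all almost simple groups, at some absolute $s$. Increasing $s$ by 1 at least halves $D_s(X,S)-1$, so a suitable $s_1$ exists. ∎

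**Proof of Theorem A.** The sum $D_s(G)$ is the supremum of the corresponding sums for the finite quotients of $G$. These quotients inherit the hypothesis, so we may assume $G$ is finite.

The probability that $\lceil a\rceil+2$ random elements lie in a common maximal subgroup is at most $\sum_{m\ge2}m^{-2}<1$. Hence $d=d(G)\le a+3$.

Take a chief series $G=N_0>\dots>N_r=1$, and write
$$F_i(s)=D_s(G/N_i,\ N_{i-1}/N_i).$$
Put $s_0=d+s_1+2\gamma+9$. If the factor $N=N_{i-1}/N_i$ is abelian, then $F_i(s_0)\le2$ by (3). If it is nonabelian, then (5) and Theorem 7.1 give
$$F_i(s_0)\le2+|N|^{\gamma+4}\bigl(|N|^{-s_0/2}+|N|^{d-s_0}\bigr)\le4.$$

If the $i$th factor has no proper supplement, then $F_i=1$. Otherwise let $M_i/N_i$ be a proper supplement of least index. Then $M_i$ is maximal in $G$, and for $u\ge0$,
$$F_i(s_0+u)\le1+3|G:M_i|^{-u}.$$
The subgroups $M_i$ are distinct, since $M_i$ contains $N_i$ but not $N_{i-1}$. Taking $u=a+4$ and applying Lemma 3.1,
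$$D_{s_0+u}(G)\le\exp\Bigl(3\sum_{M\text{ maximal}}|G:M|^{-a-4}\Bigr)\le\exp\Bigl(3\sum_{m\ge2}m^{-4}\Bigr)<2.$$
Finally, $s_0+u\le2a+s_1+2\gamma+16$. ∎

**Proof of Theorem B.** Let $S$ be the socle of $X$. By (Q1), $X/S$ is a quotient of the free prosolvable group of rank 5, which is PFG [M1]. By [MS] and Theorem A, $D_s(X/S)\le2$ for some absolute $s\ge s_1$. Lemma 3.1 and Theorem 7.1 give $D_s(X)\le4$. Hence $D_{s+2}(X)\le2$. ∎

**Proof of Theorem C.** Build the order complex of $\mathfrak C(G)$ from the empty complex by adding cosets in order of nonincreasing size. When $Hx$ is added, its link is the order complex of the interval $(H,G)$. So the total Betti number increases by at most $\beta(H,G)$. It starts at $1=\beta(G,G)$, which proves the first inequality.

By (3), (4) and Theorem 7.1, each chief factor $N$ contributes at most $|N|^{d+\gamma+5}$ in Lemma 3.1 with $s=0$. Therefore
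$$\sum_{H\le G}|G:H|\,\beta(H,G)\le|G|\,D_0(G)\le|G|^{d+\gamma+6}.\qquad∎$$
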